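# The Heisenberg–Euler Action as the Phase of External Field QED in Slowly Varying Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-particle theory determines the second-quantized Dirac scattering operator only up to a phase. We fix this phase by Schwinger's prescription, without an ultraviolet cut-off, and compute it for slowly varying electromagnetic fields $F(\epsilon x)$ on four-dimensional space-time. For generic smooth, compactly supported potentials, below a threshold of field strength that is independent of $\epsilon$, the vacuum amplitude equals $\exp\big(i\epsilon^{-4}\int L_m(F)\,d^4x+o(\epsilon^{-4})\big)$. Here $L_m$ is the full complex Heisenberg–Euler Lagrangian at the real mass $m$. No symmetry is assumed, and the fields have electric components and create pairs. Without the genericity assumption, the formula holds up to an error smaller than every power of the field strength.

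## 1 Introduction and Setup

In external field QED, a quantized Dirac field of mass $m>0$ moves in a prescribed potential $A\in C_c^\infty(\mathbb R^4,\mathbb R^4)$, into which the charge is absorbed. The one-particle equation is
$$i\gamma^\mu\nabla_\mu\psi=m\psi,\qquad \nabla_\mu=\partial_\mu+iA_\mu .\tag{1}$$
Let $\Gamma_-$ and $\Gamma_+$ be the orthogonal projectors onto the solutions with negative energy before and after the support of $A$, respectively. Their difference is Hilbert–Schmidt. Hence the scattering operator has a lift $\widetilde S$ to Fock space, unique up to a phase [SS]. Deckert and Merkl [DM] extend the construction to evolutions between Cauchy surfaces and single out the phase as the next problem. It cancels from transition probabilities, but it carries the polarization of the vacuum.

For slowly varying fields, physics has predicted this phase since the work of Heisenberg and Euler [HE] and Schwinger [Sc]. Write $F=dA=(E,B)$, and define $\mathcal E,\mathcal B\ge0$ by $\mathcal E^2-\mathcal B^2=E^2-B^2$ and $\mathcal E\mathcal B=|E\cdot B|$. The prediction is that the vacuum amplitude $\langle\Omega,\widetilde S\Omega\rangle$ is close to $\exp(i\int L_m(F)\,d^4x)$, where
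$$L_m(F)=\frac1{8\pi^2}\int_0^{e^{-i\pi/4}\infty}\frac{ds}{s^3}\,e^{-im^2s}\Big[\mathcal E\mathcal Bs^2\coth(\mathcal Es)\cot(\mathcal Bs)-1-\frac{s^2}3(\mathcal E^2-\mathcal B^2)\Big].\tag{2}$$
This formula is obtained from a calculation in a constant field.

The closest rigorous result we know is that of Gravejat, Lewin and Séré [GLS]. They derive the Pauli–Villars regulated version of (2) for static, purely magnetic fields, where the vacuum is a ground state and $L_m$ is real. The phase has been studied geometrically in [Mi] and to second order in [DMN]. Landau–Zener transitions of single solutions, in the semiclassical scaling that arises below, are analysed in [FK, CdV]. The accuracy of the locally constant approximation has been tested numerically, for example in [APS].

Here we prove the prediction for time-dependent fields with electric components. There is then no ground state, and of order $\epsilon^{-4}$ pairs are created and remain in the field for a time of order $\epsilon^{-1}$.

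We first define the phase. If $\Gamma$ is an orthogonal projector and $\mathsf P$ a bounded projector with $\|\mathsf P-\Gamma\|<1$, then
$$\Xi(\Gamma,\mathsf P)=\big(1+(\mathsf P-\Gamma)(2\Gamma-1)\big)^{-1}\mathsf P\tag{3}$$
is the projector onto $\operatorname{ran}\Gamma$ along $\ker\mathsf P$. The kernel of $\Gamma_F:=\Xi(\Gamma_-,\Gamma_+)$ is the in–out two-point function. Let $P_0$ be the free negative-energy projector and $\beta=\gamma^0$.

**Definition 1.1 (Effective action).** The in–out condensate is the distributional limit, along space-like rays,
$$\sigma(x)=\lim_{z\to0}\operatorname{tr}\beta\Big[e^{i\int_x^{x+z}A}\,\Gamma_F(x+z,x)-P_0(x+z,x)\Big].\tag{4}$$
With $\zeta\in C_c^\infty(\mathbb R^4)$ equal to $1$ near $0$, set
$$I(m)=\lim_{T\to\infty}\int\zeta(x/T)\,\sigma(x)\,d^4x,\tag{5}$$
$$W_m(A)=\int_m^\infty\Big(I(m')-\frac1{12\pi^2m'}\int(E^2-B^2)\,d^4x\Big)dm'.\tag{6}$$

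This is Schwinger's prescription $\partial_mW=-\int\langle\bar\psi\psi\rangle$. The second term in (6) is the on-shell charge renormalization, and the constant of integration makes an infinitely heavy field decouple.

### 1.1 Main Results

Put $A^\epsilon(x)=\epsilon^{-1}A(\epsilon x)$, whose field is $F(\epsilon x)$.

**Theorem 1.2 (Existence of the phase).** There is an $m_0$, depending only on a ball containing $\operatorname{supp}A$ and on a bound for finitely many derivatives of $A$, such that the following holds for $m\ge m_0$ and $0<\epsilon\le1$. The projectors of $A^\epsilon$ satisfy $\|\Gamma_+-\Gamma_-\|\le1/10$. The number $W_m(A^\epsilon)$ exists and is gauge and Lorentz invariant, and
$$|e^{iW_m(A^\epsilon)}|=|\langle\Omega,\widetilde S\Omega\rangle|.$$

Thus exactly one lift has $\langle\Omega,\widetilde S\Omega\rangle=e^{iW_m(A^\epsilon)}$, and we use that lift. By scaling, $m\ge m_0$ says that $|F|\le c\,m^2$, where $c$ depends on the shape of the field but not on $\epsilon$.

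**Definition 1.3 (Regular points).** A *massless trajectory* is a maximal solution of
$$\dot{\mathbf x}=\pm p/|p|,\qquad \dot p=E+\dot{\mathbf x}\times B,\qquad p\ne0.$$
In each time direction it either continues forever or has an *end point*, at which $p\to0$. A point $x$ is *regular* if $\mathcal E(x)>0$ and no massless trajectory has two end points of which one is $x$. Let $X_A$ be the set of non-regular points with $F(x)\neq0$, and $|X_A|$ its Lebesgue measure.

**Theorem 1.4 (Heisenberg–Euler limit).** For all $m\ge m_0$ and all $N$,
$$\limsup_{\epsilon\to0}\Big|\epsilon^4W_m(A^\epsilon)-\int L_m(F(x))\,d^4x\Big|\le C_N(A)\,m^{-N}\,|X_A|.\tag{7}$$

**Theorem 1.5 (Genericity).** Let $K$ be a closed ball. The potentials for which almost every point of $K$ is regular form a dense $G_\delta$ set in the Fréchet space of smooth potentials supported in $K$.

For such $A$ and $m\ge m_0$ we therefore have
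$$\langle\Omega,\widetilde S\Omega\rangle=\exp\Big(\frac i{\epsilon^4}\int L_m(F(x))\,d^4x+o(\epsilon^{-4})\Big).\tag{8}$$
This is non-perturbative. The limit contains the full real part of $L_m$, whose weak-field series diverges, and its exponentially small imaginary part. Taking the modulus in (8) gives Schwinger's decay rate. For an arbitrary potential, (7) still gives the Heisenberg–Euler action to all orders in $F/m^2$.

### 1.2 Outlook

We do not treat masses below $m_0$, where the amplitude may vanish and its logarithm need not exist. We do not know whether the right side of (7) can be replaced by zero when $|X_A|>0$. We also do not study the current obtained from $W_m$ by Bogolyubov's formula, whose limit would require control of a derivative of (8).

### 1.3 Notation and previous Results

We mostly use the temporal gauge, in which (1) reads $i\partial_t\psi=H(t)\psi$ with
$$H=\alpha\cdot\pi+\beta m,\qquad \pi=-i\partial_{\mathbf x}-\mathbf A,\qquad \partial_t\pi=E.$$
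The propagator is $U(t,t')$, and $P(t)=1_{(-\infty,0)}(H(t))$. All fields have bounded derivatives of all orders. Hence $H^2\ge m^2$ and $\|\pi\psi\|\le C\|H\psi\|$.

We write $\mathbf DX=\partial_tX+i[H,X]$ and identify operators on the solution space with families satisfying $\mathbf DX=0$. A prime on an operator means $\partial_m$. The trace norm is $\|\cdot\|_1$, and $\langle X\rangle_t=\langle\psi(t),X(t)\psi(t)\rangle$. The letter $\zeta$ denotes even cut-off functions equal to $1$ near the origin.

We use three standard facts.

1. If $\|\Gamma_+-\Gamma_-\|<1$, then $|\langle\Omega,\widetilde S\Omega\rangle|^2=\det(\Gamma_-\Gamma_+\Gamma_-|_{\operatorname{ran}\Gamma_-})$ [Ru].
2. The commutator function of the squared Dirac equation is
$$\Delta(x+z,x)=\frac{\operatorname{sgn}z^0}{2\pi}\Big[e^{-i\int_x^{x+z}A}\,\delta(z^2)+\theta(z^2)V(x+z,x)\Big].\tag{9}$$
Here $V$ is smooth, depends smoothly and locally on $A$, and $\operatorname{tr}V(x,x)$ is independent of $A$ [Fr]. The kernel of $U$ satisfies $\operatorname{tr}\beta U=\mathrm{const}\cdot m\operatorname{tr}\Delta$.
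3. The kernel of $\Gamma_-$ has Hadamard form [SV, Za]. So, up to continuous terms, $\operatorname{tr}\beta\Gamma_-(x+z,x)$ is a linear combination of $e^{-i\int A}/z^2$ and $\operatorname{tr}V\log(-z^2)$, with coefficients independent of $A$.

By 2 and 3, the limit (4) with $\Gamma_-$ in place of $\Gamma_F$ exists, is real, and does not depend on the ray. We shall see that $\Gamma_F-\Gamma_-$ is trace class. It therefore contributes $\sum c_j\bar\phi_j\psi_j$, with normalized solutions $\phi_j,\psi_j$ and $\sum|c_j|<\infty$. Thus $\sigma$ is a well-defined Lorentz scalar.

## 2 Proofs

The key idea is to construct a local approximation $\Pi(t)$ of the vacuum whose failure to be conserved is trace class. An exact identity then writes $W_m$ as the space-time integral of a uniformly bounded density. We find the limit of this density point by point and evaluate it by Lorentz invariance.

The operator $\Pi$ plays the role of $P^A_\Sigma+S^A_\Sigma$ in [DM], where the error is Hilbert–Schmidt. It is also a variant of Nenciu's superadiabatic projectors [Ne]. We use in addition that smearing in time smooths in space [Bo], and positive commutators in the manner of [Mo].

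**Section overview.** Section 2.1 states the properties of $\Pi$, and Section 2.2 deduces Theorems 1.2 and 1.4 from them. Sections 2.3–2.6 prove these properties. Theorem 1.5, which is purely classical, is proved in the Appendix.

### 2.1 The Operator $\Pi$

Measure lengths in units of $1/m$. The mass becomes $1$ and the field becomes $\lambda F(\kappa y)$, where
$$\lambda=m^{-2},\qquad\kappa=\epsilon/m .$$
In the estimates, $\lambda$ and $\kappa$ are independent small parameters, and primes are evaluated at mass $1$.

To view an operator *from* $x\in\mathbb R^4$ means to take it at $t=0$ for the field $\lambda F(x+\kappa y)$, in the temporal gauge with $\mathbf y\cdot\mathbf A(0,\mathbf y)=0$. This potential is smooth in $(\lambda,\kappa,x)$, with derivatives polynomially bounded in $y$. At $\kappa=0$ it describes the constant field $\lambda F(x)$. Fix $0\le\chi\in C_c^\infty(\mathbb R^3)$ with $\int\chi=1$.

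Choose a smooth real $g$ with $g=1$ on $(-\infty,-1/4]$ and $g(\xi)+g(-\xi)=1$. Define the even Schwartz function $\varphi$ by $-\frac{dg}{d\xi}=\int\varphi(s)e^{-i\xi s}ds$, and set
$$\Pi(t)=\frac12-i\,\mathrm{p.v.}\!\int\varphi(ms)\,U(t+s,t)\,\frac{ds}s .\tag{10}$$
Thus $\Pi$ applies the filter $g(i\partial_t/m)$ to a solution, and $\Pi=P_0$ for zero field. At mass $1$, differentiation gives
$$R:=\mathbf D\Pi=-\int\varphi(s)\Big(\int_0^1\alpha\cdot E(t+\theta s,\cdot)\,d\theta\Big)U(t+s,t)\,ds.\tag{11}$$

**Lemma 2.1 (Local estimates).** Viewed from $x$, the following hold.

(i) $\Pi$ and $\Pi'$ are uniformly bounded, and $\|(\Pi-P)H\|\le C\lambda$.

(ii) For $X=R$ and $X=\Pi^2-\Pi$, one has $\|\chi X\|_1\le C_N(\lambda+\kappa)^N\langle x\rangle^{-5}$.

(iii) As functions of $(\lambda,\kappa,x)$, including $\kappa=0$, the operators $\Pi,\Pi'$ are strongly continuous and $\chi X$ is continuous in trace norm.

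Moreover, for fixed $\kappa>0$, $\Pi(t)-\Gamma_\pm(t)\to0$ as $t\to\pm\infty$. The operator $R(t)$ is $C^1$ in the mass in trace norm, and $\|R\|_1+\|R'\|_1$ decays rapidly in $t$.

**Lemma 2.2 (Local condensate).** Define $\sigma_\Pi$ by (4), with $\Pi$ in place of $\Gamma_F$ and $z^0=0$. Viewed from $x$, the function $\mathfrak s(\lambda,\kappa,x)=\int\chi\sigma_\Pi$ is smooth. It is $O(\kappa^N\langle x\rangle^{-5})$ at distance at least $1$ from $\operatorname{supp}F$. There is a universal quadratic form $q$ such that
$$\mathfrak s(\lambda,0,x)=\lambda^2q(F(x))+O(\lambda^3),\qquad \int\mathfrak s\,d^4x=\lambda^2\!\int q(F)\,d^4x+O(\lambda^3+\kappa\lambda^2+\kappa^N).$$

**Proposition 2.3 (Uniform closeness).** $\sup_t\|\Pi(t)-\Gamma_-(t)\|\le C(\lambda+\kappa^{1/4})$. The constant depends only on the size of the support and on finitely many derivatives of $A$.

**Proposition 2.4 (Local limit of the vacuum).**

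(a) For a constant field $F$ with $\mathcal E>0$, the operators $U(0,t)\Pi(t)U(t,0)$ converge strongly as $t\to\pm\infty$. The limits $\Gamma_\pm^F$ are orthogonal projectors and are strongly continuous in $F$.

(b) Viewed from a regular point $x$, $\Gamma_\pm\to\Gamma_\pm^{\lambda F(x)}$ strongly as $\kappa\to0$.

**Lemma 2.5 (Phase identity).** Let $\mathsf P(t)$ be projectors with $\|\mathsf P-\Gamma_-\|\le1/2$ and $\mathsf P(t)-\Gamma_\pm(t)\to0$ as $t\to\pm\infty$. Suppose $\mathsf R=\mathbf D\mathsf P$ has the properties stated for $R$ at the end of Lemma 2.1, and put $\Xi=\Xi(\Gamma_-,\mathsf P)$. Then
$$\lim_{T\to\infty}\int\zeta(t/T)\operatorname{tr}\beta(\Gamma_F-\mathsf P)\,dt=i\,\partial_m\!\int\operatorname{tr}\mathsf R\,\Xi\,dt+i\!\int\operatorname{tr}\mathsf R[\mathsf P',\mathsf P]\,dt.\tag{12}$$
Also, the cut-off in (5) may be replaced by the cut-off $\zeta(t/T)$ in time only.

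We apply (12) to the Riesz projector $\widehat\Pi$ of $\Pi$ for the circle $|w-1|=1/2$. Let
$$G^\sharp=\frac1{2\pi i}\oint(w-\Pi)^{-1}G\,(w-\Pi)^{-1}dw.$$
Then $\mathbf D\widehat\Pi=R^\sharp$ and $\operatorname{tr}R^\sharp G=\operatorname{tr}RG^\sharp$. Also $\widehat\Pi-\Pi=(\Pi^2-\Pi)\Phi(\Pi)$, where $\Phi(w)=1/(1-w)$ near $0$ and $\Phi(w)=-1/w$ near $1$. With $\Xi=\Xi(\Gamma_-,\widehat\Pi)$ and all operators viewed from $x$, define
$$\begin{aligned}\ell_1^\epsilon(x,m)&=-m^3\Big(\mathfrak s+\operatorname{tr}\chi(\Pi^2-\Pi)\Phi(\Pi)\beta+i\operatorname{tr}\chi R\,[\widehat\Pi',\widehat\Pi]^\sharp\Big),\\ \ell_2^\epsilon(x,m)&=-i\,m^4\operatorname{tr}\chi R\,\Xi^\sharp .\end{aligned}\tag{13}$$
Write $\ell_1(F,m)$ and $\ell_2(F,m)$ for the same expressions in a constant field $F$. For $\ell_2$ we require $\mathcal E>0$ and use $\Gamma_-^{\lambda F}$ in place of $\Gamma_-$.

**Lemma 2.6 (Parallel fields).** If $E\parallel B$ and $\mathcal E,\mathcal B>0$, then, as distributions in $m>m_0$,
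$$\ell_1(F,m)+\partial_m\ell_2(F,m)=\partial_mL_m(F)-\frac{E^2-B^2}{12\pi^2m}.\tag{14}$$

### 2.2 Proofs of Main Results

*Proof of Theorems 1.2 and 1.4.*

**Step 1: a local representation.** Fix $r>\sup|F|$. For each constant field $F_0$ with $|F_0|\le2r$, take a linear potential and multiply it by a fixed cut-off. This gives a *test potential* $A_{F_0}$ whose field is $F_0$ on the unit ball.

By Proposition 2.3 we can choose $m_0$ so that $\|\Pi-\Gamma_-\|\le1/10$. We choose it so that this also holds for the test potentials, their small boosts, and all their perturbations that are small in a suitable $C^k$ norm. Then $\|\Gamma_+-\Gamma_-\|\le1/10$ and $\|\widehat\Pi-\Gamma_-\|\le1/2$. The operator $\Gamma_+-\Gamma_-$ is the time integral of $R$, so it is trace class, and by (3) so is $\Gamma_F-\Gamma_-$.

Split $\Gamma_F=\Pi+(\widehat\Pi-\Pi)+(\Gamma_F-\widehat\Pi)$ and use (12). After inserting $1=\int\chi(\cdot-\mathbf y)\,d\mathbf y$, we obtain
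$$-\epsilon^4I(m)=\int\ell_1^\epsilon\,d^4x+\partial_m\int\ell_2^\epsilon\,d^4x.\tag{15}$$
In particular, $I(m)$ exists. It is independent of $\zeta$, hence Lorentz invariant. Since $\lambda+\kappa\le2/m$, Lemmas 2.1 and 2.2 give, uniformly in $\epsilon$,
$$|\ell_2^\epsilon|\le C_Nm^{-N}\langle x\rangle^{-5},\qquad\int\ell_1^\epsilon\,d^4x=-\frac1m\int q(F)\,d^4x+O(m^{-2}).\tag{16}$$

**Step 2: pointwise limits.** If $X_n\to X$ in trace norm and $G_n\to G$ strongly and boundedly, then $\operatorname{tr}X_nG_n\to\operatorname{tr}XG$. Hence $\ell_1^\epsilon(x,m)\to\ell_1(F(x),m)$ for every $x$, and $\ell_1$ is continuous in $F$.

By Proposition 2.4 and (3), $\ell_2^\epsilon(x,m)\to\ell_2(F(x),m)$ at regular points. Where $F(x)=0$, $\ell_2^\epsilon\to0$.

The bound $\|\widehat\Pi-\Gamma_-\|\le1/2$ passes to strong limits. By Theorem 1.5, applied near the test potentials, it holds for a dense set of constant fields, and by strong continuity for all of them. So $\ell_2$ is defined and continuous on $\{\mathcal E>0,\ |F|<2r\}$, and it is $O(m^{-N})$.

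For $M>m\ge m_0$ put
$$\ell(F)=\int_m^M\ell_1(F,m')\,dm'+\ell_2(F,M)-\ell_2(F,m).$$
Lemmas 2.1 and 2.2 show that $\ell(F)=q_1(F)+O(|F|^3)$ for a quadratic form $q_1$. For every potential covered by Step 1 with $|X_A|=0$, dominated convergence in (15) gives
$$-\epsilon^4\int_m^MI(m')\,dm'\longrightarrow\int\ell(F(x))\,d^4x.\tag{17}$$

**Step 3: $\ell$ is Lorentz invariant.** Let $\Lambda$ be a small boost, and put $n(F)=\ell(\Lambda F)-\ell(F)$ on the connected open set $\mathcal O=\{\mathcal E>0,\ |F|<r\}$. The left side of (17) and the notion of a regular point are Lorentz invariant. Hence $\int n(dA)\,d^4x=0$ for generic $A$ near the test potentials.

Fix $F_0\in\mathcal O$ and a small potential $a$ supported in the unit ball. By Baire's theorem there are arbitrarily small $b$ such that both $A_{F_0}+b$ and $A_{F_0}+a+b$ are generic. Subtracting the two identities and letting $b\to0$ gives
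$$\int\big[n(F_0+da)-n(F_0)\big]d^4x=0.$$

What follows is the classical argument for null Lagrangians. Mollify $n$ locally in $F_0$ and take the second variation in $a$. Rapidly oscillating $a$ show that the Hessian of $n$ vanishes on all decomposable two-forms, which make up the quadric $E\cdot B=0$. So the Hessian is $c(F_0)$ times that of $E\cdot B$. The latter is nondegenerate, so symmetry of third derivatives forces $c$ to be constant.

Thus $n$ is an affine function plus $c\,E\cdot B$. Letting $F\to0$ shows that $n=q_1\circ\Lambda-q_1=c\,E\cdot B$. A boost acts diagonalizably on quadratic forms and fixes $E\cdot B$. A fixed vector in the range of $\Lambda-1$ must then vanish, so $c=0$.

Every $F\in\mathcal O$ is joined to a field with $E\parallel B$ by a one-parameter group of boosts along which $E^2+B^2$ decreases. Therefore Lemma 2.6, together with continuity at $\mathcal B=0$, shows that (14) holds on all of $\mathcal O$. Letting $m\to\infty$ identifies $q=(E^2-B^2)/12\pi^2$.

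**Step 4: conclusion.** By (15) and (16), the integral (6) now converges, and
$$\epsilon^4W_m(A^\epsilon)=\int\ell_2^\epsilon(x,m)\,d^4x-\int_m^\infty dm'\int\Big(\ell_1^\epsilon(x,m')+\frac{q(F(x))}{m'}\Big)d^4x .$$
By (16) and dominated convergence, the second term, including its sign, tends to $\int J(F(x))\,d^4x$, where
$$J(F)=-\int_m^\infty\big(\ell_1(F,m')+q(F)/m'\big)dm'.$$
By (14), $J+\ell_2=L_m$ on $\mathcal O$. By continuity, $|J-L_m|\le C_Nm^{-N}$ on its closure, and $J(0)=L_m(0)=0$. So only $X_A$ contributes to the left side of (7), with an integrand of size $O(m^{-N})$. This proves Theorem 1.4.

It remains to compute $|e^{iW}|$. Apply (12) to the spectral projector $\mathsf P$ of $(1-\theta(t))\Gamma_-+\theta(t)\Gamma_+$ for the interval $(1/2,\infty)$, where $\theta$ is a smooth step. This $\mathsf P$ is self-adjoint. Its condensate and the last term in (12) are therefore real. Moreover,
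$$2\operatorname{Re}\operatorname{tr}\mathsf R\,\Xi=\frac d{dt}\log\det(\Gamma_-\mathsf P\Gamma_-|_{\operatorname{ran}\Gamma_-}),$$
because $\Xi=(\Gamma_-\mathsf P\Gamma_-)^{-1}\Gamma_-\mathsf P$ and $\mathsf R=\mathsf P\mathsf R+\mathsf R\mathsf P$. Hence $\operatorname{Im}I=\partial_m\log|\langle\Omega,\widetilde S\Omega\rangle|$. By Lemma 2.1, $\|\Gamma_+-\Gamma_-\|_1\to0$ as $m\to\infty$ at fixed $\epsilon$. Integrating in $m$ completes the proof of Theorem 1.2. ∎

### 2.3 Proof of Lemmas 2.1, 2.2 and 2.5

We begin with an estimate that exploits the mass gap in an arbitrary time-like direction $u=u^0(1,\mathbf v)$, $u^2=1$. Put
$$\mathcal T_z\psi(x)=e^{i\int_x^{x+z}A}\psi(x+z),\qquad\Theta_u[k]=\int k(s)\,\mathcal T_{su}\,ds,\qquad f=u^0(E+\mathbf v\times B).$$
These operators act on solutions, and we regard them as operators on $L^2(\mathbb R^3)$ at a fixed time $t$. Each $\mathcal T_{su}$ is then unitary. Call $k$ a *gap function* if its Fourier transform is smooth and supported in $[-1/4,1/4]$. Examples are $s^j\varphi(s)$.

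**Lemma 2.7 (Gap estimate).** Let the mass be $1$ and $|F|\le1$. Suppose $|(u\cdot\partial)^jf|\le C_j\eta^{j+1}$ for all $j\ge0$, with $\eta$ bounded. Then, for every gap function $k$ and every $N$,
$$\|H\,\Theta_u[k]\,H\|\le C_N\,(u^0)^{C}\,\eta^N ,$$
where the exponent $C$ does not depend on $N$.

*Proof.* The family $\mathcal U(s)=\mathcal T_{su}$ solves $i\partial_s\mathcal U=\mathcal H(s)\mathcal U$, where
$$\mathcal H(0)=\mathcal H=u^0(H-\mathbf v\cdot\pi),\qquad\partial_s\mathcal H(s)=u^0(\alpha-\mathbf v)\cdot f(\cdot+su).$$
Put $\mathcal V(s)=\mathcal H(s)-\mathcal H$. Take $\mathbf v$ along the third axis and let $w=(u^0(1-\mathbf v\cdot\alpha))^{1/2}$. Then $\|w^{\pm2}\|\le2u^0$ and
$$w^{-1}u^0(\alpha-\mathbf v)w^{-1}=(u^0\alpha_1,u^0\alpha_2,\alpha_3),\qquad w^{-1}u^0\beta w^{-1}=u^0\beta.$$
So $w^{-1}\mathcal Hw^{-1}$ is $u^0\beta$ plus an operator anticommuting with $\beta$, and its inverse has norm at most $1/u^0$. It follows that $\|H\mathcal H^{-1}\|\le Cu^0$, and that for complex $|\xi|\le1/3$ and $j\ge1$,
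$$\|w(\mathcal H-\xi)^{-1}w\|\le3/u^0,\qquad\|w^{-1}\partial_s^j\mathcal V\,w^{-1}\|\le C_ju^0\eta^j.\tag{18}$$

Let $h(\xi)$ be operator valued and supported in $[-1/4,1/4]$, and write $\check h(s)=\int h(\xi)e^{i\xi s}d\xi$. Integration by parts gives
$$\int\check h\,\mathcal U\,ds=-\int\big(h\,(\mathcal H-\xi)^{-1}\big)^{\vee}(s)\,\mathcal V(s)\,\mathcal U(s)\,ds.$$
Expand $\mathcal V$ in $s$ to order $N$. The remainder is of size $(u^0)^C\eta^N$. Each Taylor term has the form of the left side, with a new $h$. By (18), the seminorms of $hw^{-1}$ have gained a factor $C\eta$, with no loss in $u^0$.

Start from $\check h=k\mathcal H$, which becomes bounded after the first step, and iterate $N$ times. Finally, a factor $\mathcal H$ on the right is absorbed by one more integration by parts, because $\mathcal U(s)\mathcal H=i\partial_s\mathcal U+O(u^0|s|)$. ∎

Suppose also that $|\partial^jF|\le C_j\lambda\omega^j$ with $u^0\omega\le1$. Let $b(x,s)$ be a constant matrix times a weighted average of a component of $F$ over the segment $[x,x+su]$. Taylor expansion of $b$ in $s$ and Lemma 2.7 give
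$$|\langle\phi,\Theta_u[kb]\psi\rangle|\le C_N\lambda(u^0)^C\Big(\eta^N\|H^{-1}\phi\|\,\|H^{-1}\psi\|+(u^0\omega)^N\|\phi\|\,\|\psi\|\Big).\tag{19}$$
Here we used that $HcH^{-1}$ is bounded when $c$ is a matrix function with bounded gradient. For the same reason, a cut-off with bounded gradient may be inserted in (19).

*Proof of Lemma 2.1.* (i) Put $D(s)=U(s,0)-e^{-isH}$. Since $g(H)=P$,
$$\Pi-P=-i\int\varphi(s)D(s)\,\frac{ds}s.$$
Duhamel's formula gives $\|D(s)\|\le C\lambda s^2$ and $D(s)H=i\partial_sD+O(\lambda|s|)$. One integration by parts proves the bound on $(\Pi-P)H$. The operator $\Pi'$ is bounded because $\|U'(s,0)\|\le|s|$.

Strong continuity follows on $C_c^\infty$ from finite propagation speed and dominated convergence. The limits as $t\to\pm\infty$ hold because $D(s)$ vanishes until $s$ reaches the support of the field.

(ii), (iii) Let $K[k]=\int k(s,\mathbf y)U(s,0)\,ds$, where the matrix $k$ is smooth, Schwartz in $s$, and supported in a fixed ball in $\mathbf y$. Solutions satisfy
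$$(\partial_t^2-\Delta)\psi=\sum_{|\gamma|\le1}\partial^\gamma(c_\gamma\psi),$$
with smooth coefficients whose derivatives are polynomially bounded. Moving the time derivatives onto $k$ gives
$$\Delta K[k]=K[k_0]+\sum_j\partial_jK[k_j],$$
with $k_0,\dots,k_3$ of the same type. By induction, $K[k]$ maps $L^2$ boundedly into every Sobolev space $H^N$. The inclusion of $H^4$ functions on a ball into $L^2$ is trace class, so $K[k]$ is trace class.

Parameter derivatives of $U(s,0)$, restricted to the ball, grow polynomially in $s$ by Duhamel's formula and finite propagation speed. They solve the differentiated second-order equation. The same induction therefore shows that $K[k]$ is smooth in $(\lambda,\kappa,x)$ and in the mass, in trace norm.

This applies to $\chi R$ by (11). By (19) with $u=e_0$, $\eta=C(\lambda+\kappa)$ and $\omega=\kappa$, we have $\|R\|\le C_N(\lambda+\kappa)^N$. Interpolating with the $H^8$ bound gives the same estimate for $\|\chi R\|_1$.

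If $x$ is at distance $d\ge1$ from $\operatorname{supp}F$, only $|s|\ge d/2\kappa$ sees the field. Thus $\chi R$ and $\chi R'$ are $O((\kappa/d)^N)$ in trace norm. This gives the weight in (ii) and the decay in $t$.

Applying the filter twice, and using $\mathbf D\Pi=R$, gives
$$\Pi^2-\Pi=\Theta_{e_0}[k_*]+i\int\frac{\varphi(s)}s\int_0^sU(s,s_1)R(s_1)U(s_1,0)\,ds_1\,ds ,$$
where $k_*$ is the gap function with Fourier transform $g^2-g$. The first term vanishes for zero field and is treated like $R$. After multiplication by $\chi$, the second term involves $R(s_1)$ only on a ball of radius $C+|s|$. Cover that ball by $O(\langle s\rangle^3)$ unit balls and use the results for $\chi R$. ∎

*Proof of Lemma 2.2.* Split $\varphi=\varphi\zeta+\varphi(1-\zeta)$ in (10). The second part, multiplied by $\chi$, is an operator $K[k]$, so its trace is smooth in the parameters.

In the first part use (9). Including the phase in (4), the term with $\delta(z^2)$ contributes a multiple of $|\mathbf z|^{-2}(e^{i\phi_+}+e^{i\phi_-}-2)$. The $\phi_\pm$ are fluxes through triangles, and $\phi_\pm=\pm\frac12|\mathbf z|\,\mathbf z\cdot E+O(|\mathbf z|^3)$. So this contribution tends to zero. The term with $V$ converges to a multiple of
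$$\int\frac{\varphi(s)\zeta(s)}{|s|}\operatorname{tr}\big[V(y+se_0,y)-V_{\rm free}(se_0,0)\big]ds.$$
The trace vanishes at $s=0$, so this integral converges and is smooth in the parameters. Decay away from the support follows as in Lemma 2.1.

Now expand $\mathfrak s$ in $\lambda$. At $\kappa=0$ the linear term vanishes by rotation invariance. For $\kappa>0$ it is the convolution of $A$ with a rapidly decreasing distribution. By gauge invariance this distribution annihilates constants, so the linear term has integral zero. Taylor's theorem gives the stated expansions. ∎

*Proof of Lemma 2.5.* Let $t_0$ precede the support of $A$, and solve $\mathbf DY=-i\beta$ with $Y(t_0)=[P_0',P_0]$. Then $\|Y\|\le C\langle t\rangle$ and $\Gamma_-'=[Y,\Gamma_-]$. Differentiating $\Xi\mathsf P=\Xi$, $\Xi\Gamma_-=\Gamma_-$ and $\mathbf D\mathsf P=\mathsf R$ gives
$$\mathbf D\Xi=\Xi\mathsf R(1-\Xi),\qquad\Xi'=\Xi\mathsf P'(1-\Xi)+(1-\Xi)Y\Xi,\qquad\mathbf D\mathsf P'=\mathsf R'-i[\beta,\mathsf P].$$
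The operators $b=\Xi-\mathsf P=(1-\mathsf P)b\mathsf P$ and $\Xi-\Gamma_F$ are trace class. For $\vartheta=\operatorname{tr}\mathsf P'b+\operatorname{tr}Y(\Xi-\Gamma_F)$ we obtain
$$\dot\vartheta=i\operatorname{tr}\beta(\Gamma_F-\mathsf P)+\operatorname{tr}\mathsf R'b+\operatorname{tr}\mathsf R\big((1-\Xi)(\mathsf P'+Y)\Xi-\mathsf P'\big).$$
The operators $\mathsf R$, $\mathsf P'$ and $b$ are off-diagonal with respect to $\mathsf P$. Hence $\operatorname{tr}\mathsf R\,\Xi=\operatorname{tr}\mathsf Rb$ and $\operatorname{tr}\mathsf R[\mathsf P',b]=0$. Comparing with $(\operatorname{tr}\mathsf Rb)'$ yields
$$\dot\vartheta=i\operatorname{tr}\beta(\Gamma_F-\mathsf P)+(\operatorname{tr}\mathsf R\,\Xi)'+\operatorname{tr}\mathsf R[\mathsf P',\mathsf P].\tag{20}$$

Before and after the support of $A$, the operator $\Gamma_F-P_0$ is trace class, off-diagonal with respect to $P_0$, and evolves freely. Its time frequencies therefore satisfy $|\xi|\ge2m$.

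As $t\to+\infty$, $\vartheta=\operatorname{tr}P_0'(\Gamma_F-P_0)+o(1)$. As $t\to-\infty$, $\vartheta=\operatorname{tr}[P_0',P_0](P_0-\Gamma_F)+o(1)$, because $Y-[P_0',P_0]$ commutes with $P_0$ there. So $\int\vartheta\,\partial_t\zeta(t/T)\,dt\to0$, and (20) gives (12).

For the same reason, at early and at late times $\sigma=\partial_t^2\sigma_2$ with $\sigma_2\in L^\infty_tL^1_{\mathbf x}$. At intermediate times $\sigma$ is integrable. The difference of the two cut-offs vanishes for $|x|\le cT$ and for $|t|\ge CT$, and its second time derivative is $O(T^{-2})$. Two integrations by parts show that its integral against $\sigma$ tends to zero. ∎

### 2.4 Proof of Proposition 2.3

The source $R$ acts for a time of order $\kappa^{-1}$, so smallness of $\|R\|$ is not enough. Where $\mathcal E$ is not small, we use that particles are accelerated out of the region where $R$ acts. Where $\mathcal E$ is small, we filter in a direction $u$ in which the electric field is small.

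**Two directions.** A constant field with $\mathcal E>0$ has null eigenvectors $(1,n_\pm)$, which satisfy
$$E\cdot n_\pm=\pm\mathcal E,\qquad E+n_\pm\times B=\pm\mathcal En_\pm.$$
Put $\mathbf w=(n_++n_-)/2$ and $d=(n_+-n_-)/|n_+-n_-|$. Then
$$|\mathbf w|\le1,\qquad|E+\mathbf w\times B|\le\mathcal E,\qquad d\cdot E-|d\times B|\ge\frac{\mathcal E^2}{2|E|}.\tag{21}$$
For the last inequality, its left side equals $\mathcal E(2-|n_++n_-|)/|n_+-n_-|\ge\mathcal E|n_+-n_-|/4$, while $2\mathcal E\le|E|\,|n_+-n_-|$. By taking limits, a vector $\mathbf w$ as in (21) also exists when $\mathcal E=0$.

**Lemma 2.8 (Escape estimate).** Suppose $d\cdot E-|d\times B|\ge c>0$ and $|\partial F|\le\omega_1$ everywhere. Let $a=d\cdot\pi$, and let $b(t)$ be affine with $\dot b\ge-c$. Then
$$\frac d{dt}\langle\arctan(a+b)\rangle_t\ge(c+\dot b)\,\|(a+b-i)^{-1}\psi\|^2-C\omega_1\|\psi\|^2.\tag{22}$$
In particular, $c\int_J\|H^{-1}\psi\|^2dt\le C(1+\omega_1|J|)\|\psi\|^2$ for every interval $J$.

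*Proof.* We have $\mathbf Da=d\cdot(E+\alpha\times B)\ge c$ and $\|[a,\mathbf Da]\|\le C\omega_1$. Differentiate $\arctan a=\operatorname{Re}\int_1^\infty(a+i\xi)^{-1}d\xi$ and commute the resolvents. This gives
$$\mathbf D\arctan a=(a+i)^{-1}(\mathbf Da)(a-i)^{-1}+O(\omega_1).$$
The same calculation applies to $a+b$. Finally, $\|H^{-1}\psi\|\le C\|(a-i)^{-1}\psi\|$. ∎

**Localization.** Given $x$ and $r\le1$, keep the first-order Taylor polynomial of $A$ at $x$ and cut off the remainder at scale $r$. We call the result the *modified field* $\widetilde F$. It agrees with $F$ on the ball $B(x,10r)$, and everywhere
$$|\widetilde F-F(x)|\le Cr,\qquad|\partial^j\widetilde F|\le C_jr^{1-j}\quad(j\ge1).\tag{23}$$
Solutions for the two fields with the same data at the time of $x$ have equal norms, and they agree on the corresponding double cone.

*Proof of Proposition 2.3.* We may normalize $|F|\le1$ and assume that $\varrho=\lambda+\kappa^{1/4}$ is small.

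**The partition.** Put $\delta(x)=\max(\mathcal E(x),\kappa^{1/8})$ and $r(x)=c_0\delta(x)^2$. The function $\mathcal E^2=\frac12(E^2-B^2+|(E+iB)^2|)$ is Lipschitz. So, for small $c_0$, the radius $r$ is slowly varying. By [Hö, Theorem 1.4.10] there is a partition of unity $\chi_j$, subordinate to balls $B(x_j,r_j)$, with $|\partial\chi_j|\le C/r_j$. The tenfold balls have bounded overlap, and $\delta\asymp\delta_j$ on them.

Combine the $\chi_j$ with $\operatorname{dist}(x_j,\operatorname{supp}F)>1$ into one function $\chi_\infty$. The remaining ones satisfy $\sum_j\delta_j^8\le C$. Put $\mathbf v_j=(1-\delta_j)\mathbf w_j$, where $\mathbf w_j$ is given by (21) at $x_j$, and $\mathbf w_j=0$ if $F(x_j)=0$. Put $\mathbf v_\infty=0$, and let $u_j$ be the corresponding unit vectors. The cut-offs are evaluated at $\kappa y$.

**The filters.** Define $\Pi_u$ by (10) with $\mathcal T_{su}$ in place of $U(t+s,t)$. For $\bar F=\int_0^1F(x+\theta z)\,d\theta$ and $F^*=\int_0^1(1-\theta)F(x+\theta z)\,d\theta$, direct differentiation gives
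$$[\nabla_\mu,\mathcal T_z]=iz^\nu\bar F_{\mu\nu}\mathcal T_z,\qquad\partial_{z^\mu}\mathcal T_z=(\nabla_\mu-iz^\nu F^*_{\mu\nu})\mathcal T_z.$$
Therefore
$$\mathbf D\Pi_u=\Theta_u[\varphi\,\beta\gamma^\mu u^\nu\bar F_{\mu\nu}],\qquad\partial_{u^\mu}\Pi_u=-i\nabla_\mu\Theta_u[\varphi]-\Theta_u[s\varphi\,u^\nu F^*_{\mu\nu}].\tag{24}$$

In this proof we truncate $\varphi$ smoothly at $|s|=\kappa^{-1/2}$. All vectors $u$ below have $u^0\le C\kappa^{-1/16}$. The range of $\Pi_u$ is then much smaller than the cell size $r_j/\kappa\ge c_0\kappa^{-3/4}$. So in cell $j$ we may use the modified field at $x_j$.

For the modified field, removing the truncation changes (24) by $O(\kappa^N)$. For the term with $\nabla_\mu$, this follows from
$$u\cdot\nabla\Theta_u[k]=-\Theta_u[\partial_sk],\qquad\mathcal H\Theta_u[k]=-i\Theta_u[\partial_sk]-\Theta_u[k\mathcal V].$$

**Estimates in one cell.** Suppose that $\delta_j/C\le\theta\le1$, $|\mathbf v|\le1-\theta$, and $|E+\mathbf v\times B|(x_j)\le C\theta$. Then $u^0\le\theta^{-1/2}$. By (23), Lemma 2.7 and (19) apply with
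$$\eta=C\varrho\sqrt\theta,\qquad\omega=\kappa/r_j,\qquad u^0\omega\le C\kappa^{11/16}.$$
Powers of $\eta$ absorb all powers of $u^0$. Errors $O(\kappa^N)$ are absorbed as well, since $\theta\ge\kappa^{1/8}/C$. So (24) gives
$$\|\partial_{\mathbf v}\Pi_u\|\le C\varrho\,\theta^8.\tag{25}$$

The segment from $\mathbf v_j$ to $\mathbf v_k$, for overlapping cells, satisfies these conditions with $\theta\asymp\delta_j$. So does the path $(1-\theta)\mathbf w_j$ for $\delta_j\le\theta\le1$. Hence, on cell $j$,
$$\|\Pi_{u_j}-\Pi_{u_k}\|\le C\varrho\,\delta_j^8,\qquad\|\Pi_{u_j}-\Pi_{e_0}\|\le C\varrho.\tag{26}$$

Next we bound $\int\|H^{-1}\psi\|^2dt$ over the duration of cell $j$, for a normalized solution in the modified field. If $\delta_j=\mathcal E(x_j)$ and $c_0$ is small, (21) and (23) allow Lemma 2.8 with $c\asymp\lambda\delta_j^2$ and $\omega_1=C\lambda\kappa$. The integral is then at most $C/(\lambda\delta_j^2)$. Otherwise it is at most the duration, which is bounded by $C/\kappa=C\delta_j^{-8}$. In both cases (19) gives
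$$\int|\langle\phi,\chi_j(\mathbf D\Pi_{u_j})\psi\rangle|\,dt\le C\varrho\,\delta_j^8\,\|\phi\|\,\|\psi\|.\tag{27}$$

**Summation.** Let $G=\sum_j\chi_j\Pi_{u_j}$, including $j=\infty$. Since $\sum_j\mathbf D\chi_j=0$,
$$\mathbf DG=\sum_j\chi_j\mathbf D\Pi_{u_j}+\sum_{j,k}\chi_k(\mathbf D\chi_j)(\Pi_{u_j}-\Pi_{u_k}).$$
All terms involving $\chi_\infty$ vanish. The bound $|\mathbf D\chi_j|\le C\kappa/r_j$ compensates the duration $2r_j/\kappa$ of the cell. At early times, $G=\Gamma_-+O(\kappa^N)$. So (26) and (27) yield
$$\|G(t)-\Gamma_-(t)\|\le C\varrho\sum_j\delta_j^8+O(\kappa^N)\le C\varrho .$$
Finally, $G-\Pi_{e_0}=\sum_j\chi_j(\Pi_{u_j}-\Pi_{e_0})$. Its terms act within balls of bounded overlap, so its norm is at most $C\varrho$ by (26). Removing the truncation from $\Pi_{e_0}$ costs $O(\kappa^N)$.

Only one fixed value of $N$ was needed, so only finitely many derivatives of $A$ enter. ∎

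### 2.5 Proof of Proposition 2.4

We treat $\Gamma_+$; the argument for $\Gamma_-$ is its mirror image. We absorb $\lambda$ into $F$, which does not change the regular points. Let $\psi$ have fixed normalized data in $C_c^\infty$ at $t=0$.

**Leaving the point $x$.** Let $\mathcal E(x)>0$. For small $r$, the modified field at $x$ satisfies Lemma 2.8 with a fixed $c>0$ and $\omega_1=C\kappa$. The modification does not change $\psi(t)$ for $t\le\delta/\kappa$ when $\delta$ is small. In this part of the proof all operators refer to the modified field.

Use (22) with $b=b_0-ct$, and note that $\pi/2-\langle\arctan(a+b_0)\rangle_0\le C/b_0$. At a given time $t\ge1$, choose $b_0=ct/2$. This gives
$$\tfrac\pi2-\langle\arctan(a-ct/2)\rangle_t\le C(1/t+\kappa t).\tag{28}$$
Hence both $\|H^{-1}\psi(t)\|^2$ and the probability that $a\le ct/2$ are at most $C(1/t+\kappa t)$. Now (22) with $b=0$ gives
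$$\int_L^{\delta/\kappa}\|H^{-1}\psi\|^2dt\le C(1/L+\delta).$$
By (19), $|\langle R\rangle_t|\le C\|H^{-1}\psi\|^2+C\kappa$. Therefore
$$|\langle\Pi\rangle_{\delta/\kappa}-\langle\Pi\rangle_L|\le C(1/L+\delta).\tag{29}$$

**Proof of (a).** For a constant field the error terms in $\kappa$ are absent. Then (19) and Lemma 2.8 show that $U(0,t)\Pi(t)U(t,0)$ converges strongly. Since $\|(\Pi-P)\psi(t)\|\le C\|H^{-1}\psi(t)\|\to0$, the limit is also a strong limit of orthogonal projectors, hence an orthogonal projector.

The rate $C/L$ is locally uniform in $F$, so the limit is weakly continuous in $F$. Weak convergence of orthogonal projectors to an orthogonal projector is strong. This proves (a), and it shows that in (b) we need only prove convergence of expectation values.

For fixed $L$, $\langle\Pi\rangle_L$ converges to its constant-field value as $\kappa\to0$. By (28), (29) and Lemma 2.1(i),
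$$\limsup_{\kappa\to0}\big|\langle P\rangle_{\delta/\kappa}-\langle\Gamma_+^{F(x)}\rangle_0\big|\le C\sqrt\delta.\tag{30}$$

**Macroscopic times.** Return to the original field. In the variables $\tau=\kappa t$, $\mathbf X=\kappa\mathbf y$ and with $h=\kappa^2$, the equation is
$$ih\partial_\tau\psi=\operatorname{Op}(H_\kappa)\psi,\qquad H_\kappa=\alpha\cdot p+\kappa\beta.$$
Here $\operatorname{Op}$ is the $h$-Weyl quantization and $p$ is the kinetic momentum. Let $T$ lie beyond the support of $A$.

Along subsequences, the states at $\tau=\delta$ and $\tau=T$ have matrix-valued Wigner measures $\mu_\tau$ [GMMP]. These have mass one, by finite propagation speed and the bound $\|\kappa\pi\psi\|\le C(\tau+\kappa)$. On $p\ne0$ put $\mu_\tau^\pm=\frac12\operatorname{tr}(1\pm\alpha\cdot p/|p|)\mu_\tau$.

For nonreal $w$ and $b\in C_c^\infty$,
$$(\kappa H-w)\operatorname{Op}\big(b\,(\alpha\cdot p-w)^{-1}\big)=\operatorname{Op}(b)+O(\kappa).$$
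So the spectral measure of $\kappa H$ converges to that of $\alpha\cdot p$ under $\mu_\tau$. Consequently,
$$\mu^-_\tau(p\ne0)\le\liminf\langle P\rangle_{\tau/\kappa}\le\limsup\langle P\rangle_{\tau/\kappa}\le1-\mu^+_\tau(p\ne0).\tag{31}$$
At $\tau=\delta$ this also holds for the modified field. By (28) and Chebyshev's inequality, the compact set
$$Z_\delta=\{|\mathbf X|\le\delta,\ |p|\le\sqrt\delta,\ d\cdot p\ge c\delta/2\}$$
has $\mu_\delta$-mass at least $1-C\delta$.

For small $\delta$, no massless trajectory starting in $Z_\delta$ at time $\delta$ has a later end point. Indeed, $\frac d{d\tau}d\cdot p\ge c$ near $x$, so these trajectories satisfy $|p|\ge c\tau/2$ up to a fixed time $\tau_0>0$. They are uniformly Lipschitz. If the claim failed along a sequence $\delta\to0$, a limit curve would contain a trajectory with two end points, one of them $x$. This contradicts regularity.

Let $b$ be a compactly supported function on $p\ne0$, transported by the massless flow of sign $\pm$. Write $H_\kappa=e(2\mathsf p-1)$, where $e=\pm\sqrt{p^2+\kappa^2}$ and $\mathsf p$ is the corresponding eigenprojector. Derivatives of $\mathsf p$ anticommute with $2\mathsf p-1$, so
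$$\partial_\tau(b\mathsf p)+\tfrac12\big(\{H_\kappa,b\mathsf p\}-\{b\mathsf p,H_\kappa\}\big)=(\partial_\tau b+\{e,b\})\mathsf p+b\,\partial_\tau\mathsf p+e\{\mathsf p,b\}.$$
The first term on the right is $O(h)$. The others are off-diagonal, so their sum is $-i[H_\kappa,b_1]$ for a bounded symbol $b_1$. Hence the expectation of $\operatorname{Op}(b\mathsf p+hb_1)$ changes by $O(h)$ between the times $\delta$ and $T$.

Take $0\le b\le1$ with $b=1$ on $Z_\delta$ at time $\delta$. We get $\mu_T^\pm(p\neq0)\ge\mu_\delta^\pm(Z_\delta)$. By (31), the limit points of $\langle P\rangle_{T/\kappa}=\langle\Gamma_+\rangle_0$ and of $\langle P\rangle_{\delta/\kappa}$ differ by at most $C\delta$. Combine this with (30) and let $\delta\to0$. ∎

### 2.6 Proof of Lemma 2.6

We restore the mass and take $E=\mathcal Ee_3$. Decompose with respect to the momentum along $e_3$ and the Landau levels. Independently of $m$, the Hamiltonian splits into the blocks
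$$H_n(k)=k\sigma_3+m\sigma_1+\rho_n\sigma_2,\qquad\rho_n=\operatorname{sgn}(n)\sqrt{2|n|\mathcal B},\quad n\in\mathbb Z,$$
where $\dot k=\mathcal E$. In each block we choose the time origin so that $k=\mathcal Et$.

The trace per unit volume of an operator built from these blocks is
$$\frac{\mathcal E\mathcal B}{4\pi^2}\sum_n\int\operatorname{tr}X_n(\mathcal Et)\,dt.\tag{32}$$
By polar decomposition, (32) converges absolutely whenever $\chi X$ is trace class. This covers all terms of (13) except $\mathfrak s$.

**The term $\mathfrak s$.** Let $\omega=(k^2+\rho_n^2+m^2)^{1/2}$. In a block, $\partial_m^jU(s,0)=O(|s|^j)$ and
$$\partial_m^jU=H^{-1}\big(i\partial_s\partial_m^jU-j\sigma_1\partial_m^{j-1}U\big),\qquad\|H(s)^{-1}\|\le C\langle s\rangle/\omega.$$
Each use of this identity in (10), followed by integration by parts, gains a factor $\omega^{-1}$ and loses one power of $s$ at the origin. Four steps give $\partial_m^5\Pi=O(\omega^{-4})$. Cutting out $|s|\le\omega^{-1/2}$ and taking one step gives $\Pi'=O(\omega^{-1/2})$.

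After five derivatives in $m$, the point splitting is therefore unnecessary. The term $\mathfrak s$ is then also given by an absolutely convergent sum (32), minus the free expression.

**One block.** Let $f=(f_1,f_2)$ be the solution spanning the range of $\Gamma_-$. The calculation leading to (20), with $\Gamma_F$ omitted, gives
$$-\operatorname{tr}\sigma_1\widehat\Pi-i\operatorname{tr}R^\sharp[\widehat\Pi',\widehat\Pi]-i\,\partial_m\operatorname{tr}R^\sharp\Xi=-i\dot\vartheta,$$
where $\vartheta$ is determined by $\widehat\Pi\,\partial_m(\widehat\Pi f)=\vartheta\,\widehat\Pi f$. As $t\to\pm\infty$, we have $\widehat\Pi\to\frac12(1\mp\sigma_3)$ and $\widehat\Pi'\to0$. So, as a distribution in $m$, the integral of the left side over $[-T,T]$ equals
$$-i\,\partial_m\log\big(f_2(T)/f_1(-T)\big)+o(1).$$

The Landau–Zener solution [Ze, SAN] gives, locally uniformly in $m$ and with $\nu=\nu_n=(m^2+\rho_n^2)/2\mathcal E$,
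$$\frac{f_2(T)}{f_1(-T)}=\mathrm{const}\cdot(m+i\rho_n)\,\frac{e^{-\pi\nu/2}}{\Gamma(1+i\nu)}\,e^{i\mathcal ET^2}(2\mathcal ET^2)^{i\nu}\,(1+o(1)).$$
The phases of $m+i\rho_n$ cancel between $n$ and $-n$. Up to terms affine in $z=m^2$, the block $n$ therefore contributes $\partial_mw_n$, where
$$w_n=i\log\Gamma(1+i\nu_n)-\tfrac i2\log\nu_n .$$

**Summation.** The integral representation of the trigamma function gives, along the ray in (2),
$$\partial_z^3w_n=-\frac12\int s^2\coth(\mathcal Es)\,e^{-i(z+2|n|\mathcal B)s}\,ds.$$
On this ray, $\sum_ne^{-2i|n|\mathcal Bs}=-i\cot(\mathcal Bs)$. The free expression to be subtracted is
$$\partial_z^3\;2\!\int\frac{d^3p}{(2\pi)^3}\sqrt{p^2+z}=\frac1{8\pi^2z}=\frac i{8\pi^2}\int e^{-izs}\,ds,$$
with the derivatives taken under the integral. The total is
$$\frac i{8\pi^2}\int\big[\mathcal E\mathcal Bs^2\coth(\mathcal Es)\cot(\mathcal Bs)-1\big]e^{-izs}\,ds=\partial_z^3\Big(L_m-\frac{E^2-B^2}{24\pi^2}\log z\Big).$$
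The operator $\partial_m^6$ involves only $\partial_z^3,\dots,\partial_z^6$. So the two sides of (14) agree after five derivatives in $m$, and they differ by a polynomial. The integrals of both sides over $[m,m+1]$ tend to zero as $m\to\infty$, by Lemmas 2.1 and 2.2. Hence the polynomial vanishes. ∎

## Appendix: Proof of Theorem 1.5

The compactness argument used for $Z_\delta$ in Section 2.5 shows that the set of regular pairs $(x,A)$ is open. So the measure of the non-regular part of $K$ is upper semicontinuous in $A$. By Baire's theorem, it suffices to make this measure arbitrarily small by arbitrarily small perturbations.

**Making $\mathcal E$ positive.** Take $K$ to be the unit ball and $A_1=e^{-1/(1-|x|^2)}(x^0dx^1+x^2dx^3)$. Its invariant $E\cdot B$ is analytic inside $K$ and nonzero at the centre, hence nonzero almost everywhere. For almost every $x$, the invariant $E\cdot B$ of $A+\theta A_1$ is then a nonzero polynomial in $\theta$. By Fubini's theorem we may assume $\mathcal E>0$ almost everywhere in $K$.

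It remains to make almost every point of a given compact set $K'\subset\{\mathcal E>0\}$ regular.

**Trajectories with a given end point.** Put $\mathbf p=(\pm|p|,p)$ and $ds=dt/\mathbf p^0$. The equations of motion become
$$dx/ds=\mathbf p,\qquad d\mathbf p/ds=F(x)\mathbf p.$$
At the zero $(x,0)$ of this vector field, the linearization has eigenvalues $0,\pm\mathcal E,\pm i\mathcal B$. By (21), a trajectory with end point $x$ has $|p|\asymp|t-x^0|$. It therefore approaches $(x,0)$ exponentially fast in $s$.

We use the unstable manifold theorem with parameters [CFL] in the following form. Suppose the linearization at a zero has exactly one eigenvalue with positive real part, and that this eigenvalue is simple. Then the orbits that approach the zero exponentially as $s\to-\infty$ form a curve tangent to the eigenvector. The curve depends smoothly on parameters. The same holds with $s$ reversed.

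Thus exactly one trajectory has end point $x$ for each sign and each time direction. The relevant eigenvectors have nonzero time components. So the position $\mathbf x(t;x)$ is smooth in $t$, $x$ and parameters, and $\partial\mathbf x(t;x)/\partial\mathbf x$ is the identity at $t=x^0$.

**A null set.** At any given time, the phase-space points whose trajectories have a later end point form a null set. To see this, take a grid of times of mesh $\eta$. At some grid time such a trajectory has $|p|\le C\eta$ and lies in a bounded region. The flow preserves Lebesgue measure, so the set has measure $O(\eta^{-1}\eta^3)$ for every $\eta$.

**Perturbation.** Fix $x_0\in K'$, a sign and, say, the forward direction. Choose $t_1$ slightly larger than $x_0^0$. Add a scalar potential, supported in the interior of $K$ and in $t_1\le t\le t_1+\eta$, which produces the electric field $k\,\theta_\eta(t)$ near the trajectory. Here $k\in\mathbb R^3$ and $\int\theta_\eta=1$.

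Consider the map sending $(\mathbf x,k)$ to the position and momentum at time $t_1+\eta$. At $k=0$ its differential is block triangular up to $O(\eta)$. Its diagonal blocks are $\partial\mathbf x(t_1)/\partial\mathbf x$ and the identity. For small $\eta$ it is therefore a local diffeomorphism. This remains true for $x$ near $x_0$ and under further small perturbations.

After time $t_1+\eta$ the field does not depend on $k$. So the pairs $(\mathbf x,k)$ that lead to a second end point form a null set.

Cover $K'$ by finitely many such neighbourhoods, for both signs and both time directions, and use all the corresponding perturbations together. By Fubini's theorem, for almost every small value of the parameters, almost every point of $K'$ is regular. ∎

## References

[APS] I. A. Aleksandrov, G. Plunien, V. M. Shabaev, Locally-constant field approximation in studies of electron-positron pair production in strong external fields, arXiv:1811.01419.

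[Bo] H.-J. Borchers, Field operators as $C^\infty$ functions in spacelike directions, Nuovo Cimento 33 (1964).

[CdV] Y. Colin de Verdière, The level crossing problem in semi-classical analysis II, Ann. Inst. Fourier 54 (2004).

[CFL] X. Cabré, E. Fontich, R. de la Llave, The parameterization method for invariant manifolds I, II, Indiana Univ. Math. J. 52 (2003).

[DM] D.-A. Deckert, F. Merkl, External field QED on Cauchy surfaces for varying electromagnetic fields, arXiv:1505.06039.

[DMN] D.-A. Deckert, F. Merkl, M. Nöth, Vacuum polarisation without infinities, arXiv:2307.02233.

[FK] C. Fermanian Kammerer, Semi-classical analysis of a Dirac equation without adiabatic decoupling, Monatsh. Math. 142 (2004).

[Fr] F. G. Friedlander, *The Wave Equation on a Curved Space-Time*, Cambridge University Press, 1975.

[GLS] P. Gravejat, M. Lewin, É. Séré, Derivation of the magnetic Euler–Heisenberg energy, arXiv:1602.04047.

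[GMMP] P. Gérard, P. Markowich, N. Mauser, F. Poupaud, Homogenization limits and Wigner transforms, Comm. Pure Appl. Math. 50 (1997).

[HE] W. Heisenberg, H. Euler, Folgerungen aus der Diracschen Theorie des Positrons, Z. Phys. 98 (1936).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[Mi] J. Mickelsson, Vacuum polarization and the geometric phase: gauge invariance, J. Math. Phys. 39 (1998).

[Mo] E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, Commun. Math. Phys. 78 (1981).

[Ne] G. Nenciu, Linear adiabatic theory. Exponential estimates, Commun. Math. Phys. 152 (1993).

[Ru] S. N. M. Ruijsenaars, Charged particles in external fields II, Commun. Math. Phys. 52 (1977).

[SAN] S. N. Shevchenko, S. Ashhab, F. Nori, Landau–Zener–Stückelberg interferometry, Phys. Rep. 492 (2010).

[Sc] J. Schwinger, On gauge invariance and vacuum polarization, Phys. Rev. 82 (1951).

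[SS] D. Shale, W. F. Stinespring, Spinor representations of infinite orthogonal groups, J. Math. Mech. 14 (1965).

[SV] H. Sahlmann, R. Verch, Microlocal spectrum condition and Hadamard form for vector-valued quantum fields in curved spacetime, Rev. Math. Phys. 13 (2001).

[Za] J. Zahn, The renormalized locally covariant Dirac field, Rev. Math. Phys. 26 (2014).

[Ze] C. Zener, Non-adiabatic crossing of energy levels, Proc. R. Soc. Lond. A 137 (1932).
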